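# Arc Algebras and Extension Quivers for the Lie Superalgebras $\mathfrak q(n)$ and $\mathfrak{sq}(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$, we identify each integral block of finite-dimensional $\mathfrak q(n)$-supermodules with the module category of an explicit graded superalgebra of arc diagrams. We deduce the Ext quiver, a uniform bound on the degrees of its relations, and the representation type. Adjoining one odd generator gives the integral blocks of $\mathfrak{sq}(n)$.

## 1 Introduction

The Cartan subalgebra of the queer Lie superalgebra $\mathfrak q(n)$ has a nonzero odd part. As a result, highest weight spaces are Clifford modules, a simple module can extend its own parity shift, and the integral blocks are in general not highest weight categories.

The finite-dimensional irreducible characters were found in [P] for typical weights and in [PS, B] in general. The blocks of $\mathfrak q(2)$ were described in [MM]. Grantcharov and Serganova [GS] gave quivers and relations for $\mathfrak q(3)$ and $\mathfrak{sq}(3)$, and computed self-extensions for all $n$. Brundan and Davidson [BD2] identified the half-integral blocks with Khovanov arc algebras. Gorelik [G] found a necessary condition for an extension between two simple modules taken up to parity. For integral weights her condition is sufficient when the weights are large enough, but not in general. Arc algebras are also available for $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(r|2n)$ and $\mathfrak p(n)$ [BS, ES, Ne]. To our knowledge, the principal block of $\mathfrak q(n)$ has not been described for any $n\ge4$.

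In this paper we describe all integral blocks of $\mathfrak q(n)$ and $\mathfrak{sq}(n)$. Weights that are neither integral nor half-integral are typical, so together with [BD2] this accounts for every block of $\mathfrak q(n)$. We do not treat non-integral weights of $\mathfrak{sq}(n)$. Our algebras are given by a basis and a multiplication rule; we bound the degrees of the relations but do not list a minimal set.

Several ideas are borrowed. The plan of tensoring a typical module with powers of the natural one and comparing with arc diagrams is that of Brundan and Stroppel [BS]. Our algebra extends Khovanov's [Kh] by strands ending on a wall, in the spirit of open-closed field theories [LP]. We define it through a semisimple deformation, as in Lee's work [L]. The generators in Section 3 are modelled on quiver Hecke superalgebras [KKT], and Proposition 3.5 on the commutation of induction and restriction in [KK]. The trace in Section 4 is a modified trace in the sense of [GKP].

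Section 2 defines the algebras and states the main theorems. Section 3 develops the diagram calculus. Section 4 deforms the projective modules and identifies their homomorphisms with diagrams. Section 5 computes the quiver, and Section 6 treats $\mathfrak{sq}(n)$.

## 2 Preliminaries and main theorem

### 2.1 The category $\mathcal F$

Let $\mathfrak g=\mathfrak q(n)$ over $\mathbb C$, with natural module $V$. The kernel of the odd trace $\operatorname{otr}$ is $\mathfrak{sq}(n)$. Let $\mathcal F$ be the category of finite-dimensional $\mathfrak g$-supermodules that are semisimple over $\mathfrak g_{\bar0}$ and have integer weights, with even morphisms. The symbols $\operatorname{Hom}$ and $\operatorname{End}$ include odd maps, and tensor products follow the sign rule. We write $\mathrm{Cl}_k$ for the Clifford superalgebra of rank $k$, and $\bar k\in\{0,1\}$ for the parity of $k$.

Up to the parity shift $\Pi$, the simple objects are the $L(\lambda)$, where $\lambda_1\ge\dots\ge\lambda_n$ are integers and only $0$ may repeat. Let $P(\lambda)$ be the projective cover of $L(\lambda)$. The *core* $\chi$ of $\lambda$ is the set of nonzero entries whose negatives are not entries. By [S], $\mathcal F=\bigoplus_\chi\mathcal F_\chi$. Fix $\chi$ and put
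$$\ell=n-|\chi|.$$
A positive integer $a$ is *free* if neither $a$ nor $-a$ lies in $\chi$. We identify a weight with core $\chi$ with the set $\lambda$ of free $a$ such that $\pm a$ are entries. The weight then has $z(\lambda)=\ell-2|\lambda|$ zero entries.

### 2.2 Cup diagrams

Place the free integers on a horizontal line, with a vertical *wall* to their left. The *cup diagram* of $\lambda$ is drawn below the line, without crossings:

1. Going from right to left, join each $a\in\lambda$ by a *cup* to the nearest unused point on its right that is not in $\lambda$.
2. Join the leftmost $z=z(\lambda)$ remaining points to the wall by *hooks*. Denote these points by $h_1>\dots>h_z$.
3. Draw a downward *ray* from every other point.

Let $\delta_j$ be the coordinate weights. For strictly decreasing $\nu\in\mathbb Z^n$ put
$$\mathrm{ch}_\nu=\prod_{i<j}\frac{e^{\delta_i}+e^{\delta_j}}{e^{\delta_i}-e^{\delta_j}}\sum_{w\in S_n}\operatorname{sgn}(w)e^{w\nu}.$$
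We use the following case of the Main Theorem of [B].

**Theorem 2.1 (Brundan).** *The character of $L(\lambda)$ occurs in $\mathrm{ch}_\nu$ with nonzero coefficient if and only if $\nu$ has core $\chi$ and the set $\nu$ consists of $h_2,h_4,\dots$ and one end of each cup of $\lambda$.*

### 2.3 Tangles and Clifford modules

A *tangle* $X$ is a crossingless diagram of strands and circles in a rectangle, up to isotopy. It has $m$ *top points*, $r$ *feet* on the bottom side, numbered from the left, and $z$ *wall points* on the left side, numbered upwards. Put $\ell=m-r$, so that $z\equiv\ell\pmod 2$. A cup diagram cut off far to the right is a tangle with the same $\ell$ as before.

If $X$ and $Y$ have the same $m$ and $r$, the *closed diagram* $D=X\overline Y$ is obtained by placing the mirror image of $Y$ on top of $X$.

An *orientation* of a tangle or closed diagram assigns to each component $C$ a number $\sigma_C\in\{1,\sqrt{-1}\}$. Writing $s_C=\sigma_C^2$, we require $s_C=1$ if $C$ meets the wall, and $s_C=(-1)^j$ if $C$ contains a foot numbered $j$.

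Two feet of $X$ that are joined to each other have opposite parities. If some foot of $X$ is joined to the wall, then the first foot is joined to the wall or to another foot of $X$. Hence $D$ is orientable exactly when the $j$-th feet of $X$ and $Y$ are joined for all $j$. Its components are then these *lines*, *circles*, and *arcs* with both ends on the wall. Only the circles have a choice of orientation.

Let $\gamma_1,\gamma_2,\dots$ be odd anticommuting generators with $\gamma_a^2=(-1)^a$. For even $z$ let $S_z=(\mathbb C^{1|1})^{\otimes z/2}$. Here $\gamma_{2j-1},\gamma_{2j}$ act on the $j$-th factor, and their difference kills its even vector. For $z,z'$ of equal parity define
$$\mathcal C(z,z')=\begin{cases}\operatorname{Hom}_{\mathbb C}(S_z,S_{z'}),& z\text{ even},\\ \{\phi\in\mathcal C(z+1,z'+1):\gamma_{z'+1}\phi=(-1)^{|\phi|}\phi\gamma_{z+1}\},& z\text{ odd}.\end{cases}$$
These spaces form a category with $\mathcal C(z,z)=\mathrm{Cl}_z$. It has a functor $\phi\mapsto\phi^+\in\mathcal C(z+1,z'+1)$, given by $\phi\otimes1$ for even $z$ and by inclusion for odd $z$.

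Let $X,Y$ have $z,z'$ wall points. Each wall point $p$ of $D=X\overline Y$ gives an operator $\Gamma_p$ on $\mathcal C(z,z')$. It is $\phi\mapsto\gamma_a\phi$ for the $a$-th point of $Y$, and $\phi\mapsto(-1)^{|\phi|}\phi\gamma_a$ for the $a$-th point of $X$. These operators anticommute, their squares alternate in sign along the wall, and $\mathcal C(z,z')$ is a simple module over the Clifford algebra they generate. So, for orientable $D$, there is a homogeneous vector $g_D\neq0$, unique up to a scalar, such that
$$\Gamma_pg_D=\Gamma_{p'}g_D\quad\text{for every arc }\{p,p'\}.$$

Let $W(D)$ be the space of $\mathcal C(z,z')$-valued functions on the orientations of $D$. Choose one end of each arc. For a set $I$ of circles and a set $J$ of chosen ends, consider the vector
$$\prod_{C\text{ circle}}\sigma_C^{-1}\prod_{C\in I}s_C\ \otimes\ \prod_{p\in J}\Gamma_p\,g_D. \tag{2.1}$$
Give it degree $4|I|+2|J|-2\#\{\text{circles}\}-\#\{\text{arcs}\}$. These vectors form a basis, and their degrees define an increasing filtration of $W(D)$.

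### 2.4 The arc superalgebra

An orientation of $X\overline Y$ is a pair $(T',T)$ of orientations of $Y$ and $X$ that agree at the top points. Regard its indicator function as a matrix unit $e_{T'T}$. Matrix multiplication and composition in $\mathcal C$ make the spaces
$$\mathcal A(X,Y)=W(X\overline Y)$$
the morphism spaces of a category.

Let $\pi=\prod\sqrt\sigma$, the product over the $m$ top points, with $\sqrt\sigma\in\{1,(1+\sqrt{-1})/\sqrt2\}$. Filter $\mathcal A(X,Y)$ by giving $\pi v$ the degree $\deg v+\ell$, for each vector $v$ in (2.1).

**Proposition 2.2.** *Composition in $\mathcal A$ respects the filtrations, and identities have degree at most $0$.*

The proof, in Section 3.1, computes products by surgery. Define the graded superalgebra
$$A_\ell=\bigoplus_{\lambda,\mu}A_\ell(\lambda,\mu),\qquad A_\ell(\lambda,\mu)=\operatorname{gr}\mathcal A(\lambda,\mu),$$
where $\lambda,\mu$ run over cup diagrams. It depends only on $\ell$, and not on where the diagrams are cut off.

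A basis consists of the orientable diagrams $\lambda\overline\mu$ with at most one *dot* on each circle and on each arc. The undotted diagram is denoted by $g_{\lambda\mu}$. In $A_\ell(\lambda,\lambda)$, a cup $C$ gives an even dot $y_C$ of degree $4$, the class of $s_C$. The hook at $h_a$ gives an odd dot $\xi_a$ of degree $2$, the class of $\gamma_a$.

### 2.5 Main theorem

**Theorem 2.3.** *For a suitable choice of the parities of the modules $L(\lambda)$, there is an isomorphism of superalgebras*
$$\bigoplus_{\lambda,\mu}\operatorname{Hom}(P(\lambda),P(\mu))\cong A_\ell\otimes\mathrm{Cl}_{\overline{|\chi|}}$$
*that matches the summands indexed by $(\lambda,\mu)$. Thus $\mathcal F_\chi$ is equivalent to the category of finite-dimensional right $A_\ell$-supermodules if $|\chi|$ is even, and of ungraded right $A_\ell$-modules if $|\chi|$ is odd.*

**Theorem 2.4.** *The following spaces are one-dimensional.*

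1. *$\operatorname{Ext}^1(L(\lambda),\Pi L(\lambda))$, if $z(\lambda)>0$.*
2. *$\operatorname{Ext}^1(L(\mu),\Pi^aL(\lambda))$ and $\operatorname{Ext}^1(L(\lambda),\Pi^{a+1}L(\mu))$, if $\mu=\lambda\cup\{h_{a+1}\}$ with $1\le a<z(\lambda)$.*
3. *$\operatorname{Ext}^1(L(\lambda),L(\mu))$ and $\operatorname{Ext}^1(L(\mu),L(\lambda))$, if $\mu$ is obtained from $\lambda$ by replacing the left end of a cup by its right end, and this cup either lies inside another cup or has no hook ending to its right.*

*Up to applying $\Pi$ to both arguments, there are no other extensions between simple objects. (For odd $|\chi|$ we have $\Pi L(\lambda)\cong L(\lambda)$.)*

*The corresponding generators of $A_\ell$ have degrees $2$, $1$ and $2$. All relations among them follow from those of degree at most $6$.*

Item 1 is [GS, Theorem 4.1].

Let $\Theta$ be the odd derivation of $A_\ell$ with $\Theta(g_{\lambda\mu})=\Theta(y_C)=0$ and $\Theta(\xi_a)=2\cdot1_\lambda$. Its existence is shown in Section 6. Let $p(a)$ be the number of free integers that are at most $a$. Define $A^{\mathfrak{sq}}_\chi=A_\ell\oplus A_\ell\partial$, with $\partial$ odd, by the relations
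$$\partial f-(-1)^{|f|}f\partial=\Theta(f),$$
$$\partial^21_\lambda=\sum_{b\in\chi}\frac1b\,1_\lambda+\sum_{\substack{\text{cups }C=(a,b)\text{ of }\lambda\\ a<b}}(-1)^{\ell+p(a)}\Big(\frac1{a^2}-\frac1{b^2}\Big)y_C.$$

**Theorem 2.5.** *The analogue of $\mathcal F$ for $\mathfrak{sq}(n)$ is the direct sum, over all cores $\chi$, of the categories of finite-dimensional right supermodules over $A^{\mathfrak{sq}}_\chi\otimes\mathrm{Cl}_{\overline{|\chi|}}$.*

**Corollary 2.6.** *The category $\mathcal F_\chi$ has finite type for $\ell\le1$, is tame for $\ell=2$, and is wild for $\ell\ge3$.*

*Proof.* We have $A_0=\mathbb C$ and $A_1=\mathbb C[\xi]/(\xi^2)$. For $\ell=2$, the category is equivalent to the principal block of $\mathfrak q(2)$ or the standard block of $\mathfrak q(3)$, and these are special biserial [MM, GS].

For $\ell\ge3$, take $\lambda$ with $\lfloor\ell/2\rfloor$ large and widely spaced elements. By Theorem 2.4 it has $\ell$ incoming and $\ell$ outgoing arrows. Moving its largest element to the right step by step gives an infinite path of branch vertices in the separated quiver. This quiver therefore contains a finite connected graph that is neither Dynkin nor Euclidean. ∎

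**Remark 2.7.** For the principal block of $\mathfrak q(3)$, item 2 joins $L(0)$ to $L(1,0,-1)$ and $L(2,0,-2)$. Item 3 gives no arrow between the latter two, since the cup $(1,2)$ has a hook ending at $3$. This is the quiver of [GS, Theorem 2.8(5)].

For the standard block, the even endomorphisms of $P(1,0,0)$ form an exterior algebra on two generators. So the relation printed as $bah=hba$ in [GS, Theorem 2.8(4)] comes out here as $bah=-hba$.

## 3 Tangle calculus

### 3.1 Surgery

The vector $g_D$ depends only on the matching of wall points. Write $\cup_a\in\mathcal C(z-2,z)$ and $\cap_a\in\mathcal C(z,z-2)$ for the vectors of the matchings that join the points $a,a+1$ on one side and pass all other points through.

**Lemma 3.1.** *Let $g_1\in\mathcal C(z,z')$ and $g_2\in\mathcal C(z',z'')$ be the vectors of two matchings. Glue the matchings along the $z'$ middle points, and regard factors $\gamma_a$ inserted in the product $g_2g_1$ as dots. Then:*

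- *Up to sign, dots slide along strands and cancel in pairs.*
- *The product is zero if some closed loop has no dot.*
- *If each loop has one dot and there are no other dots, the product is a nonzero multiple of the vector of the glued matching.*

*Proof.* Sliding is the defining property of $g_1$ and $g_2$. When a dot slides from one end of a glued arc to the other, the signs combine to the sign in the definition of $\Gamma_p$. So the product in the last assertion is a multiple of the required vector.

For an undotted loop put $v=\sum(-1)^a\gamma_a$, summed over its middle points. Then $vg_1=0=g_2v$, and $v$ supercommutes with the dots. Inserting $v\gamma_a+\gamma_av=2$ shows that the product vanishes.

Finally, $g_2\mathrm{Cl}_{z'}g_1\ne0$ because $\mathrm{Cl}_{z'}$ is a simple superalgebra. By the first two assertions, this forces the product in the third to be nonzero. ∎

A *saddle* is a planar surgery that reconnects two pieces of a closed diagram $D$, giving a diagram $D'$. Define $W(D)\to W(D')$ as follows. On orientations common to $D$ and $D'$, multiply by the value $\sigma$ at the saddle. On other orientations of $D'$, put zero.

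**Lemma 3.2.** *The saddle map raises degrees by at most $2$.*

*Proof.* Omit the factors $\sigma_C^{-1}$ of (2.1) from the notation. Up to a nonzero constant, the map is given by this table.

| Surgery | Map |
|---|---|
| two circles merge | $s_1^as_2^b\mapsto s^{a+b}$ |
| a circle splits | $1\mapsto s_1+s_2$, $\ s\mapsto1+s_1s_2$ |
| a circle merges with an arc or line | $1\mapsto1$, $\ s\mapsto\pm1$ |
| a circle splits off an arc or line | $1\mapsto s\pm1$ |

In each case the bound follows from the degrees in (2.1). A saddle between a line and an arc or another line gives a non-orientable diagram, so the map is zero.

It remains to replace two arcs $\{p_1,p_2\},\{p_3,p_4\}$ by $\{p_1,p_4\},\{p_3,p_2\}$. Write $\Gamma_i$ for $\Gamma_{p_i}$. The vector $(\Gamma_1-\Gamma_2)g_{D'}$ is nonzero, and it is killed by $\Gamma_1-\Gamma_2$ and by $\Gamma_1-\Gamma_2+\Gamma_3-\Gamma_4$. Hence it is proportional to $g_D$. So the map adds at most one dot. ∎

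*Proof of Proposition 2.2.* Stack $Y\overline Z$ on $X\overline Y$, assuming both are orientable. Join the corresponding feet and the corresponding wall points of the two copies of $Y$. We compute the product in four steps, where $z$ is the number of wall points of $Y$.

First compose the Clifford parts. The number of arcs drops by $z$. By Lemma 3.1, each new loop uses up a dot. It also carries the indicator of $\sigma=1$, which is $\sigma^{-1}(1+s)/2$ and has degree $2$. So this step raises degrees by at most $z$.

Next delete the loops formed by doubling the wall-to-wall strands of $Y$. Each deletion lowers the degree by $2$.

Then sum over the common orientation of the two copies of each closed circle of $Y$. The sum $\sum_\sigma\sigma^{-2}s^a$, for $0\le a\le 2$, vanishes unless $a=1$. So degrees do not increase.

Finally, perform a saddle on each doubled cup of $Y$, outermost first. The required factors $\sigma$ come from one of the two copies of $\pi$, which is a constant times $\prod_{\text{cups of }Y}\sigma$.

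The total increase is at most $\#\{\text{hooks of }Y\}+2\#\{\text{cups of }Y\}=\ell$. This proves the first assertion.

For the identity of $X$, a closed circle contributes the indicator $\sigma^{-1}\sigma'^{-1}(s+s')/2$, of degree $0$. A cup contributes degree $-2$ to $\pi^{-1}1_X$. The element $1\in\mathrm{Cl}_z$ is the vector of the identity matching. The matching of $X\overline X$ arises from that one by a saddle for each wall-to-wall strand, so $1$ has degree at most $-\#\{\text{hooks}\}$. The sum is at most $-\ell$. ∎

For $\phi\in\mathcal C(z,z)$ let $\operatorname{tr}\phi$ be $\operatorname{str}\phi$ if $z$ is even, and $\operatorname{str}(\phi\gamma_{z+1})$ if $z$ is odd. It is a nonzero multiple of the coefficient of $\gamma_1\cdots\gamma_z$.

For an orientation $\nu$ of the top points, let $\operatorname{tr}_\nu(e_{T'T}\otimes\phi)$ be $\operatorname{tr}\phi$ if $T=T'$ restricts to $\nu$, and $0$ otherwise. For morphisms $f\colon X\to Y$ and $f'\colon Y\to X$ of pure parity, we have $\operatorname{tr}_\nu(ff')=\pm\operatorname{tr}_\nu(f'f)$.

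**Lemma 3.3.** *For every nonzero $f\in A_\ell(\lambda,\mu)$ there is $f'\in A_\ell(\mu,\lambda)$ such that $f'f$ spans the one-dimensional top component of $A_\ell(\lambda,\lambda)$, which has degree $2\ell$.*

*Proof.* On $\mathcal A(\lambda,\lambda)$, the coefficient of the top basis vector is a combination of the $\operatorname{tr}_\nu$ in which all coefficients are nonzero. It therefore gives a perfect pairing of $\mathcal A(\mu,\lambda)$ with $\mathcal A(\lambda,\mu)$. This pairing vanishes when the degrees sum to less than $2\ell$.

The degrees in both spaces are symmetric about $\ell$. Counting dimensions, the associated graded pairing is perfect too. Now choose $f'$ dual to the lowest homogeneous component of $f$. ∎

### 3.2 Words

Let $R=\mathbb C[[\hbar]]$, $K=\mathbb C((\hbar))$ and $t=\hbar^4$. Let $\mathcal H(X,Y)\subset\mathcal A(X,Y)\otimes K$ be the $R$-span of the elements $\hbar^jf$ with $\deg f\le j$. Then $\mathcal H$ is a category, and $\mathcal H/\hbar\mathcal H=\operatorname{gr}\mathcal A$.

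Fix $N\ge n$ and put $r=N-n$. A *configuration* $\beta=(k_1,\dots,k_N)\in\{0,1,2\}^N$ records numbers of particles on sites $1,\dots,N$. A *$\beta$-tangle* is a tangle with $r$ feet whose top points are the sites with $k_a=1$.

For $0\le i<N$, let $\alpha_i\in\mathbb Z^N$ be the change in $\beta$ when a particle moves from site $i$ to site $i+1$. Site $0$ is the wall. If $\beta+\alpha_i$ is a configuration, define $F_iX$ by adding on top of $X$ a *rung*, that is, a strand from site $i$ to site $i+1$. Each end of the rung is attached to the top point at its site if there is one, and otherwise becomes a new top point. An end at site $0$ becomes a new highest wall point. The same rule defines a $(\beta-\alpha_i)$-tangle $E_iX$.

An orientation gives each particle a *colour* $\epsilon=\pm1$. A doubly occupied site has one particle of each colour. The colour of a single particle is determined by
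$$s=\epsilon\,(-1)^{\,r-1+\#\{\text{particles to its right}\}}. \tag{3.1}$$
Extending an orientation over a rung amounts to moving a particle to a site that has no particle of its colour. Formula (3.1) also holds for the moving particle and its rung; for $i=0$ it determines the colour of the new particle.

Define $F_i$ on morphisms by
$$e_{T'T}\otimes\phi\longmapsto\sum_Be_{T'B,\,TB}\otimes\phi,$$
where $B$ runs over the possible moves and $\phi$ is replaced by $\phi^+$ if $i=0$.

This functor respects filtrations. Indeed, a rung that does more than slide an endpoint adds a cup, a hook, a cap, or a hook followed by a cap. A cup adds a circle to the closed diagram and raises $m$ by $2$. A hook adds an arc and raises $m$ by $1$. A cap lowers $m$ by $2$ and acts by the map of Lemma 3.2.

Let $X_\varnothing$ consist of $r$ vertical strands, with configuration $(1^r,0^n)$. A word $w=w_1\cdots w_d$ stands for the tangle $F_{w_d}\cdots F_{w_1}X_\varnothing$. Its length $d$ is determined by its configuration.

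**Lemma 3.4.** *In $\mathcal H$, up to parity shifts, every $\beta$-tangle is a direct sum of cup diagrams, and every cup diagram is a summand of a word.*

*Proof.* We remove closed components as in [BN]. If $X$ is $X'$ with an extra circle, then, naturally in $Y$,
$$\mathcal H(X,Y)=\hbar^{-2}\sigma^{-1}\mathcal H(X',Y)\oplus\hbar^2\sigma\,\mathcal H(X',Y).$$
If $X$ is $X'$ with an extra strand joining the wall points $a,a+1$, then Lemma 3.1 gives
$$\mathcal H(X,Y)=\hbar^{-1}\mathcal H(X',Y)\cap_a\ \oplus\ \hbar\,\mathcal H(X',Y)\cap_a\gamma_a.$$
Non-orientable tangles are zero objects. The first assertion follows by Yoneda's lemma.

For the second, induct on $\sum_a ak_a$. A cup diagram $\lambda$ is a summand of $F_i\lambda'$ for some cup diagram $\lambda'$ in each of these cases:

- $i\ge1$ and $k_i<k_{i+1}$;
- $\lambda$ has a cup $(i,i+1)$;
- $i=0$, and either $k_1=2$ or a hook ends at site $1$.

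In each case $F_i\lambda'$ is $\lambda$, possibly with an extra circle or wall-to-wall strand. If none of the cases applies, then $\lambda=X_\varnothing$. ∎

### 3.3 Generators

Whenever both tangles are defined, let $\psi\colon F_iF_jZ\to F_jF_iZ$ be the following morphism.

| Case | Relation between the tangles | $\psi$ | Degree |
|---|---|---|---|
| $\lvert i-j\rvert\ge2$ | isotopic | $1$ | $0$ |
| $\lvert i-j\rvert=1$ | differ by a saddle | $\sigma$ on common orientations | $2$ |
| $i=j\ge1$ | both are $Z$ with a new circle | $\sigma^{-1}\sigma'^{-1}$ | $-4$ |
| $i=j=0$ | both are $Z$ with a new wall-to-wall strand | $\gamma_{z+1}-\gamma_{z+2}$ | $-2$ |

In the third row, $\sigma$ and $\sigma'$ are the values on the new circle in the source and target. The degree bounds follow by applying Lemmas 3.1 and 3.2 to the identity. In each case the bound is $-2(\alpha_i,\alpha_j)$, for the standard scalar product on $\mathbb Z^N$.

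The morphism $\psi$ depends only on the colours of the moving particles and on the configuration. Hence it is natural in $Z$, with the sign rule in the last case.

**Proposition 3.5.** *Under composition and the functors $F_i$, the morphisms of $\mathcal H$ between words are generated over $R$ by the identities, the dots $ts$ and $\hbar^2\gamma_a$ on rungs, and the elements $\hbar^{-2(\alpha_i,\alpha_j)}\psi$.*

*Proof.* Induct on the length. Consider $\mathcal H(F_iX,F_jY)$ for words $X,Y$.

Suppose that $i=j$ and the last rung contains no cap. Then the closed diagram is $X\overline Y$, possibly with one extra circle or arc. The morphism space is spanned by $F_i\mathcal H(X,Y)$ and its product with a dot.

In the remaining cases $Z=E_jX$ is defined, and the closed diagrams $(F_iZ)\overline Y$ and $(F_iX)\overline{F_jY}$ are isotopic. This is clear for $|i-j|\ge2$. For $|i-j|=1$, the shared site has $0$ particles in one of $X,Y$ and $2$ in the other, so the two rungs form a single strand in either order. For $i=j$, both diagrams cap off $X$ and $Y$ separately.

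Define $\eta\colon X\to F_jZ$ according to how $F_jE_jX$ differs from $X$:

- the identity, if they are isotopic;
- $\sigma^{-1}$, for a new circle;
- $\cup_{z+1}$, for a new wall-to-wall strand;
- the saddle morphism, if $j\ge1$ and $k_j=k_{j+1}=1$;
- $\cup_{z+1}$ followed by a saddle, if $j=0$ and $k_1=1$.

Its degree is at most $0,-2,-1,2,1$ respectively. This equals $m(X)-m(Z)$ in each case. Consider
$$\Psi\colon\mathcal A(F_iZ,Y)\to\mathcal A(F_iX,F_jY),\qquad f\mapsto F_j(f)\,\psi\,F_i(\eta).$$

We claim that $\Psi$ is bijective. It is the tensor product of a map on functions and a map on Clifford parts.

On functions, it sends the indicator of an orientation to a nonzero multiple of the indicator of the corresponding orientation. For $i\ne j$, this holds because two different moves that can each be undone can be undone in either order. For $i=j$, it holds because all matrix entries of $\psi$ between the orientations of the two rungs are nonzero.

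On Clifford parts, $\Psi$ is the identity if $j\neq0$. If $j=0$, it is $\phi\mapsto\phi^+\cup_a$ up to a nonzero scalar, where $a$ is the last wall point of $F_iZ$. This map is bijective by Lemma 3.1.

Since $m=N-\sum_a(k_a-1)^2$, the degree of $\Psi$ is at most
$$m(X)-m(Z)-2(\alpha_i,\alpha_j)=m(F_iX)-m(Y).$$
The closed diagrams are isotopic, so the graded dimensions of source and target differ by exactly this shift. Hence $\Psi$ is an isomorphism of filtered spaces with that shift.

By Lemma 3.4, $1_Z$ is a sum of morphisms of $\mathcal H$ that factor through words. Insert this expression and use the naturality of $\psi$. Every element of $\mathcal H(F_iX,F_jY)$ becomes a sum of terms $F_j(f_1)\,\hbar^{-2(\alpha_i,\alpha_j)}\psi\,F_i(f_2)$, where $f_1,f_2$ are morphisms of $\mathcal H$ between shorter words. ∎

## 4 Deformed projective modules

### 4.1 Deformation

Let $\mathcal F_R$ consist of the $\mathfrak g\otimes R$-supermodules, finitely generated over $R$, on which the twisted action $u-t\operatorname{tr}(u)$ of $\mathfrak g_{\bar0}=\mathfrak{gl}(n)$ integrates to $GL(n)$.

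Modules induced from $R$-free $\mathfrak g_{\bar0}$-modules of this kind are projective. By Frobenius reciprocity, homomorphisms from a projective to an $R$-free object form a free $R$-module, compatibly with base change to $\mathbb C$ and to $K$. Idempotents lift, so every projective object of $\mathcal F$ has a projective lift, unique up to isomorphism.

Over $K$ all highest weights have the form $\tilde\nu=\nu+(t,\dots,t)$, with $\nu\in\mathbb Z^n$ strictly decreasing. They satisfy $\tilde\nu_i+\tilde\nu_j\neq0$ for all $i,j$. By the theory of typical modules [P], the category over $K$ is semisimple. Its simple modules $L_K(\nu)$ have character $2^{\lceil n/2\rceil}\mathrm{ch}_\nu$, shifted by $t$, and endomorphism algebra $K\otimes\mathrm{Cl}_{\bar n}$. These facts descend from $\overline K$ because $K$ contains square roots of the $\tilde\nu_i$.

By characters, $L_K(\nu)\otimes V$ is, up to parity, the sum of two copies of each $L_K(\nu+\delta_j)$ with $\nu+\delta_j$ strictly decreasing.

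By [HKS, Theorem 7.4.1], $M\otimes V^{\otimes d}$ carries the following $\mathfrak g$-endomorphisms, natural in $M$:

- the flips $\tau_k$ of adjacent copies of $V$;
- odd involutions $c_k$ on the copies of $V$;
- commuting even operators $x_k$, given by the action of a fixed tensor $x\in\mathfrak g\otimes\operatorname{End}_{\mathbb C}V$ on $(M\otimes V^{\otimes(k-1)})\otimes V$.

The element $c_k$ anticommutes with $x_k$ and commutes with the other $x_l$. We normalize them so that
$$\tau_kx_k=x_{k+1}\tau_k-1-c_kc_{k+1}.$$
Put $q(a)=a(a+1)$. By [BD1, Lemma 3.2], $x^2$ acts by $q(\tilde\nu_j)$ on the $(\nu+\delta_j)$-component of $L_K(\nu)\otimes V$.

Nazarov's intertwiners [Na] are
$$\Phi_k=\tau_k+(x_k-x_{k+1})^{-1}+c_kc_{k+1}(x_k+x_{k+1})^{-1}. \tag{4.1}$$
They satisfy the braid relations and interchange $x_k,c_k$ with $x_{k+1},c_{k+1}$. Where $x_k^2=q(a)$ and $x_{k+1}^2=q(b)$, we have
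$$\Phi_k^2=1-\frac1{(x_k-x_{k+1})^2}-\frac1{(x_k+x_{k+1})^2}=\frac{((a-b)^2-1)(a+b)(a+b+2)}{(a-b)^2(a+b+1)^2}. \tag{4.2}$$

### 4.2 Seminormal form

Let $\nu^0=(-r-1,\dots,-N)$. The module $L(\nu^0)$ is projective. Its lift $P^0$ has generic fibre $L_K(\nu^0)$ and endomorphism algebra $R\otimes\mathrm{Cl}_{\bar n}$.

A *path* $T$ is a sequence of strictly decreasing weights that starts at $\nu^0$ and raises one entry by $1$ at each step. Paths ending at $\nu$ are the standard tableaux of shape $\nu-\nu^0$, so we call the steps *boxes*.

A box raising an entry $b$ has *residue* $i=b$ and colour $\epsilon=1$ if $b\ge0$. It has residue $i=-b-1$ and colour $\epsilon=-1$ if $b<0$. In both cases $q(b+t)=q(i+\epsilon t)$. We consider only residues less than $N$.

Encode a weight by placing on site $a$ a particle of colour $+1$ if $a$ is an entry, and one of colour $-1$ if $-a$ is not an entry. A box of residue $i$ then moves a particle of its own colour from site $i$ to site $i+1$. The $a$-th box of residue $0$ has colour $(-1)^a$. By (3.1), *the paths with residue word $w$ are the orientations of the tangle $w$*. Weights with core $\chi$ correspond to a single configuration, for which $m-r=n-|\chi|$.

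Let $M_w$ be the summand of $P^0\otimes V^{\otimes d}$ on which each $x_k^2-q(w_k)$ is nilpotent modulo $\hbar$. Then $M_w\otimes K=\bigoplus_TM_T$, summed over paths with word $w$. On $M_T$ we have $x_k^2=q(w_k+\epsilon_kt)$, where $\epsilon_k$ is the colour of the $k$-th box. By dimension, $\operatorname{End}M_T$ is the Clifford algebra generated by $\operatorname{End}P^0$ and all the $c_k$ and $c_kx_k$.

Fix $\sqrt{q(i)}$ for each $i>0$. Let $P_w\subset M_w$ be the summand on which $x_k\equiv\sqrt{q(w_k)}$ modulo the radical, for all $k$ with $w_k\ne0$. If $w_k$ is the $a$-th zero in $w$, define $\gamma_a$ by
$$c_kx_k=\sqrt{-1}\,\hbar^2\sqrt{1+(-1)^at}\;\gamma_a. \tag{4.3}$$
Then $\gamma_a^2=(-1)^a$.

Let $z$ be the number of zeros in $w$. Let $\mathcal B\cong R\otimes\mathrm{Cl}_{\bar n+z}$ be generated by $\operatorname{End}P^0$ and the $c_k$ with $w_k=0$. It acts on $P_w$ and supercommutes with the $\gamma_a$.

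Two consecutive boxes $B,B'$ can be interchanged, except when both residues are $0$, or when the residues differ by $1$ and the colours agree. In these exceptional cases $\Phi_k$ vanishes on $M_T$.

Suppose that $B,B'$ can be interchanged and have residues $i\le j$. If $j\le i+1$, their colours are opposite. When $B$ is added first, its rung has $s=\theta\epsilon_B$, where $\theta$ is the sign in (3.1). This sign is determined by the word. *It is also determined by the pair $B,B'$.* Indeed, a box determines how many particles of its own colour lie to the right of the moving particle, and the particle moved by $B'$ sits on site $i$ or $i+1$.

We now choose scalars with $\rho(B,B')\rho(B',B)=\Phi_k^2$.

- If $j\ge i+2$, put $\rho(B,B')=1$.
- If $j=i+1$, put $\rho(B,B')=\hbar^2\sigma$, where $\sigma$ is the value at the saddle.
- If $j=i$, then $x_k-x_{k+1}=\epsilon_ktu$ on $P_w$, with $u\in R^\times$ independent of $T$. By (4.2), $\Phi_k^2=-(u'/tu)^2$ with $u'\in1+t^2R$. Put $\rho(B,B')=\rho(B',B)=\theta\sqrt{-1}\,u'/(tu)$.

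On a path in which $B$ immediately precedes $B'$, divide $\Phi_k$ by $\rho(B,B')$; do the same for the opposite order. These scalars depend only on the ordered pair of boxes, so the normalized intertwiners satisfy the Coxeter relations.

A reduced expression carrying one standard tableau to another passes only through standard tableaux. We therefore obtain matrix units $e_{T'T}$ for paths with a common endpoint. They commute with $\mathcal B$ and the $\gamma_a$, because the boxes of residue $0$ always occur in the same order. Consequently
$$\operatorname{Hom}(P_w,P_{w'})\otimes K=\mathcal A(w,w')\otimes\mathcal B\otimes_RK. \tag{4.4}$$
This identification respects composition, and $F_i$ corresponds to tensoring with $V$ and restricting to a summand.

Let $\mathcal E(w,w')$ be the set of elements of $\mathcal A(w,w')\otimes K$ that map $P_w$ into $P_{w'}$. Since $\mathcal B$ is the Clifford algebra of a unimodular form,
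$$\operatorname{Hom}(P_w,P_{w'})=\mathcal E(w,w')\otimes_R\mathcal B.$$

**Lemma 4.1.** $\mathcal H(w,w')\subset\mathcal E(w,w')$.

*Proof.* We check the generators of Proposition 3.5. We have $x_k^2=q(w_k)+t^2+(2w_k+1)\epsilon_kt$, so $t\epsilon_k\in\mathcal E$. By (4.3), $\hbar^2\gamma_a\in\mathcal E$. This gives the dots. Moreover, power series in the $t\epsilon_k$ with nonzero constant term are units of $\mathcal E$.

Let $w_k\ne w_{k+1}$. Then $x_k^2-x_{k+1}^2$ is invertible on $M_w$, so $\Phi_k$ lies in $\mathcal E$. If the residues differ by at least $2$, then (4.2) is a unit, and $\Phi_k$ is $\psi$ times a unit. If they differ by $1$, then (4.2) is $(\epsilon_k-\epsilon_{k+1})t$ times a unit. On interchangeable boxes this is $t\sigma^2$ times a unit, so $\Phi_k$ is $\hbar^2\psi$ times a unit.

Let $w_k=w_{k+1}\ne0$. Compress $\tau_k$ to the summand $P_w$; the last term of (4.1) disappears. The matrix of $\psi$ has diagonal entries $s$ and off-diagonal entries $-\sqrt{-1}$. Hence $-\theta u$ times the compression is
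$$t^{-1}\big(u'\psi+(1-u')s\big).$$
Since $1-u'\in t^2R$, we get $t^{-1}\psi\in\mathcal E$.

Let $w_k=w_{k+1}=0$. Then $\Phi_k=0$, which says
$$\tau_k=\pm(2t)^{-1}(c_k-c_{k+1})(c_kx_k-c_{k+1}x_{k+1}).$$
As $(c_k-c_{k+1})^2=2$, formula (4.3) gives $\hbar^{-2}(\gamma_a-\gamma_{a+1})\in\mathcal E$. ∎

### 4.3 A trace

Let $\operatorname{ptr}\colon\operatorname{End}(M\otimes V)\to\operatorname{End}(M)$ be the partial supertrace. It is a map of $\operatorname{End}(M)$-bimodules, it is defined over $R$, and it sends the flip on $(M'\otimes V)\otimes V$ to $1$.

For $f\in\mathcal A(w,w)\otimes K$, extended by zero outside $P_w\otimes K$, put
$$\operatorname{Tr}f=\operatorname{ptr}^d\Big(f\prod_{w_k=0}c_k\Big).$$
This lies in $\operatorname{End}P^0$ whenever $f\in\mathcal E(w,w)$.

**Lemma 4.2.** *We have $\operatorname{Tr}=\sum_\nu\omega(\nu)\operatorname{tr}_\nu$, with all $\omega(\nu)\in\hbar^{-2\ell}R^\times$.*

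*Proof.* Let $e_j$ project $L_K(\nu)\otimes V$ onto its $(\nu+\delta_j)$-component. The partial traces of $e_j$, $e_jc$, $e_jcx$ and $e_jx$ supercommute with $\operatorname{End}L_K(\nu)$, so they are scalars. The second and third are odd, hence zero. The first is zero because $e_j$ commutes with the odd involution $c$. Put $t_j=\operatorname{ptr}(e_jx)$.

Suppose $\nu-\delta_i$ is strictly decreasing, and apply $\operatorname{ptr}$ to the flip on $L_K(\nu-\delta_i)\otimes V\otimes V$. Its diagonal blocks are given by (4.1), since those of $\Phi_1$ vanish. We find that the function
$$1+\sum_j\frac{t_j}{\zeta-q(\tilde\nu_j)}$$
vanishes at $\zeta=q(\tilde\nu_i-1)$.

Each maximal run of consecutive entries of $\nu$ provides one possible pole and one such zero. So the function equals $\prod_{i=1}^n\big(\zeta-q(\tilde\nu_i-1)\big)/\big(\zeta-q(\tilde\nu_i)\big)$. Taking residues gives
$$t_j=2\tilde\nu_j\,\frac{\Delta(\nu+\delta_j)}{\Delta(\nu)},\qquad\Delta(\nu)=\prod_{i<k}\frac{\nu_i-\nu_k}{\tilde\nu_i+\tilde\nu_k}.$$

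Now take partial traces one factor at a time. The value $\operatorname{Tr}(e_{T'T}\otimes\prod_{a\in J}\gamma_a)$ is zero if $T\ne T'$, because at some stage we obtain a map between different isotypic components. It is also zero unless $J=\{1,\dots,z\}$.

In the remaining case, it is a fixed sign times $\Delta(\nu)/\Delta(\nu^0)$ times a product over the boxes of $\nu-\nu^0$. A box raising the entry $b$ contributes $b+t$ times a unit depending only on $b$. If its residue is $0$, it contributes a further factor $\hbar^{-2}$, by (4.3). So the value depends only on $\nu$.

There are $\lfloor z/2\rfloor$ boxes with $b=0$, and $\lfloor\ell/2\rfloor$ pairs $i<k$ with $\nu_i+\nu_k=0$. Since $z\equiv\ell\pmod2$, the $\hbar$-adic valuation is
$$4\lfloor z/2\rfloor-2z-4\lfloor\ell/2\rfloor=-2\ell.\qquad∎$$

**Proposition 4.3.** $\mathcal E=\mathcal H$.

*Proof.* By Lemmas 3.4 and 4.1, $\mathcal E$ extends to cup diagrams, and it suffices to prove equality there. Suppose that $f\in\mathcal H(\lambda,\mu)\setminus\hbar\mathcal H(\lambda,\mu)$ and $\hbar^{-1}f\in\mathcal E$.

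Fix an orientation $\nu$ of $\lambda$. The element $f_0=e_{\nu\nu}\otimes\gamma_1\cdots\gamma_{z(\lambda)}$ represents a nonzero class of degree $2\ell$. By Lemma 3.3, $\hbar^{2\ell-1}f_0\in\mathcal E(\lambda,\lambda)$.

Choose a word $w$ and morphisms $\iota\colon\lambda\to w$ and $\iota'\colon w\to\lambda$ of $\mathcal H$, of pure parity, with $\iota'\iota=1$. By Lemma 4.2,
$$\operatorname{Tr}(\iota\,\hbar^{2\ell-1}f_0\,\iota')=\pm\hbar^{2\ell-1}\omega(\nu)\operatorname{tr}_\nu(f_0).$$
The right side has valuation $-1$, while the left side is integral. This is a contradiction. ∎

### 4.4 Proof of Theorem 2.3

Take $N$ so large that $[1,N]$ contains the absolute values of the core and the cups and hooks of a given finite set of diagrams. By Lemma 3.4 and Proposition 4.3, these diagrams define projective objects of $\mathcal F_R$ with morphism spaces $\mathcal H(\lambda,\mu)\otimes_R\mathcal B$.

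The rank of $\mathcal B$ is congruent to $n+\ell$, hence to $|\chi|$, modulo $2$. Cutting by a primitive even idempotent of $\mathcal B$ gives projectives $P_\lambda$ with
$$\operatorname{Hom}(P_\lambda/\hbar,\,P_\mu/\hbar)=A_\ell(\lambda,\mu)\otimes\mathrm{Cl}_{\overline{|\chi|}}.$$
The algebra $A_\ell(\lambda,\lambda)$ is local, so $P_\lambda/\hbar$ is isomorphic to some $P(\lambda')$, up to parity.

By construction, $L_K(\nu)$ occurs in $P_\lambda\otimes K$ exactly when $\nu$ is an orientation of $\lambda$. By (3.1), this means that $\nu$ has core $\chi$ and consists of $h_2,h_4,\dots$ and one end of each cup.

On the other hand, reduce a lattice in $L_K(\nu)$ modulo $\hbar$. This shows that $L_K(\nu)$ occurs in the lift of $P(\lambda')$ exactly when $L(\lambda')$ occurs in $\mathrm{ch}_\nu$. By Theorem 2.1, $\lambda$ and $\lambda'$ have the same orientations. These determine the cups, so $\lambda'=\lambda$.

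We have obtained the isomorphism over every finite set $\Sigma$ of weights. Each $\Sigma$ admits only finitely many choices of parities, so by compactness one global choice works for all $\Sigma$.

The isomorphisms over $\Sigma$ then form a torsor under an algebraic group, namely the automorphism group of a finite-dimensional superalgebra with its distinguished idempotents. Those that extend to a given larger set form a coset of a closed subgroup. Descending chains of such cosets stabilize. The inverse system is therefore Mittag-Leffler with nonempty terms, and it has a compatible family of elements. This family is the required isomorphism.

The equivalences of categories follow because the $P(\lambda)$ and their parity shifts are projective generators, and $(A_\ell\otimes\mathrm{Cl}_1)_{\bar0}\cong A_\ell$. ∎

## 5 Quiver and relations

### 5.1 The Ext quiver

Two cup diagrams differ by an *elementary move* in either of two situations:

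- a saddle involving a cup and another cup, a ray or a hook, for which $g_{\lambda\mu}$ has degree $2$;
- joining two adjacent hooks into a cup, or the reverse, for which $g_{\lambda\mu}$ has degree $1$.

**Lemma 5.1.** *Every $g_{\lambda\mu}$ with $\lambda\ne\mu$ is, up to a nonzero scalar, a product of elementary moves.*

*Proof.* By mirror symmetry, assume that $\mu$ has a cup that is not in $\lambda$. Take a shortest such cup $(a,b)$. All cups inside it belong to $\lambda$.

Since $\lambda\overline\mu$ is orientable, the strands of $\lambda$ at $a$ and $b$ are two hooks, or one of them is a cup. So an elementary move takes $\lambda$ to a diagram $\kappa$ containing the cup $(a,b)$. Passing from $\lambda\overline\mu$ to $\kappa\overline\mu$ adds a circle in the saddle case, and turns an arc into a circle in the other case. Thus
$$\deg g_{\lambda\mu}=\deg g_{\kappa\mu}+\deg g_{\lambda\kappa}.$$

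The product $g_{\kappa\mu}g_{\lambda\kappa}$ is nonzero in $\mathcal A$. Indeed, every orientation of $\lambda\overline\mu$ orients $\kappa$, and no loop arises in Lemma 3.1. The product lies in the lowest step of the filtration, so it is proportional to $g_{\lambda\mu}$. Now induct on the degree. ∎

In particular, $A_\ell$ is nonnegatively graded and its degree zero part is spanned by the $1_\lambda$. Let $J$ be its positive part. Then $J/J^2$ is spanned by elementary moves and dots. We determine which of these survive.

*Moves of degree one.* They all survive. Joining the hooks at $h_a,h_{a+1}$ gives $\mu=\lambda\cup\{h_{a+1}\}$. The Clifford parts of $g_{\lambda\mu}$ and $g_{\mu\lambda}$ are $\cap_a$ and $\cup_a$.

For odd $a$, the definition of $S_z$ shows that $\cup_a$ is even and $\cap_a$ is odd. Since $\cap_a\cup_{a\pm1}$ is a nonzero multiple of the identity, the parities are reversed for even $a$. Writing $C$ for the new cup, Lemma 3.1 gives, up to nonzero scalars,
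$$g_{\mu\lambda}g_{\lambda\mu}=\xi_a-\xi_{a+1},\qquad g_{\lambda\mu}g_{\mu\lambda}=0,\qquad g_{\lambda\mu}\xi_ag_{\mu\lambda}=y_C. \tag{5.1}$$

*Odd dots.* The first two products in (5.1) span $J^2\cap A_\ell(\lambda,\lambda)$ in degree $2$. So exactly one odd loop survives at $\lambda$ when $z(\lambda)>0$.

*Even dots.* A saddle followed by its reverse is proportional to $y_C+y_{C'}$ if it involves two cups, and to $y_C$ if it involves a cup and a ray. An outer cup can either be opened into two hooks or be put in a saddle with a ray. By (5.1) and induction on nesting, every $y_C$ lies in $J^2$.

*Saddles.* All saddles are even. A saddle between a cup and a hook is the product of opening the cup and joining the other adjacent pair among the three hooks, so it lies in $J^2$.

Two moves of degree one never change the rays. If they preserve the number of cups, they change at most one cup. Hence saddles between two cups, or between a cup and a ray, survive.

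In one of its two directions, each saddle replaces the left end of a cup by its right end. It involves a hook exactly when that cup is outer and has a hook ending to its right.

By Theorem 2.3, this proves the assertions of Theorem 2.4 about $\operatorname{Ext}^1$.

### 5.2 Relations

Let $\widetilde A_\ell$ be the path algebra on these generators modulo all relations of degree at most $6$. The surjection $\widetilde A_\ell\to A_\ell$ is bijective in degrees at most $6$. We show by induction on $\ell$ that it is bijective. The cases $\ell\le1$ are clear.

Fix two consecutive free points. Inserting a cup $C$ there gives a graded homomorphism $\iota\colon A_{\ell-2}\to A_\ell$. By induction, it lifts to $\widetilde A_\ell$.

For each $\lambda$, define a set $\Xi_\lambda$ according to its strands at these two points. Here $\kappa$ is the diagram containing $C$ from the proof of Lemma 5.1.

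| Strands of $\lambda$ | $\Xi_\lambda$ |
|---|---|
| the cup $C$ itself | $\{1_\lambda,\ y_C\}$ |
| a different cup and another strand | $\{g_{\lambda\kappa}\}$ |
| two hooks, at $h_a$ and $h_{a+1}$ | $\{g_{\lambda\kappa},\ g_{\lambda\kappa}\xi_a\}$ |
| a ray and a ray or hook | $\varnothing$ |

Let $\mu$ contain $C$. Let $\lambda^-$ and $\mu^-$ be obtained by deleting $C$ from $\kappa$ (or from $\lambda$, in the first row) and from $\mu$. The proof of Lemma 5.1, together with sliding dots, shows that
$$A_\ell(\lambda,\mu)=\bigoplus_{b\in\Xi_\lambda}\iota\big(A_{\ell-2}(\lambda^-,\mu^-)\big)\,b, \tag{5.2}$$
with basis diagrams corresponding up to nonzero scalars.

Elements of $\Xi_\lambda$ have degree at most $4$, and arrows have degree at most $2$. So the product of an element of $\Xi_\lambda$ with an arrow can be rewritten by (5.2) already in $\widetilde A_\ell$. Hence the sum over $\lambda$ of the lifted right sides of (5.2) is a right ideal containing $1_\mu$. This proves bijectivity for the pair $(\lambda,\mu)$ whenever $\mu\ne\varnothing$. The mirror argument applies when $\lambda\ne\varnothing$.

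Finally, a path from $\varnothing$ to itself is a product of loops and of excursions that begin with an arrow $g_{\varnothing\kappa}$. By the cases already proved, the rest of such an excursion is $g_{\kappa\varnothing}$ followed by a polynomial in the $\xi_a$. So $\widetilde A_\ell(\varnothing,\varnothing)$ is generated by $\xi_1,\dots,\xi_\ell$. These satisfy the exterior relations, which have degree $4$. Its dimension is therefore at most $2^\ell=\dim A_\ell(\varnothing,\varnothing)$. This completes the proof of Theorem 2.4. ∎

## 6 Blocks for $\mathfrak{sq}(n)$

Restriction to $\mathfrak{sq}(n)$ has an exact right adjoint that kills no nonzero module. So the restrictions of the $P(\lambda)$, with their parity shifts, are projective generators. We compute the homomorphisms between them.

### 6.1 An odd endomorphism

Fix an odd $\overline H\in\mathfrak g$ with $\operatorname{otr}\overline H=1$. If $f$ is an $\mathfrak{sq}(n)$-homomorphism between $\mathfrak g$-modules, then $[\overline H,f]$ is a $\mathfrak g$-homomorphism. Hence, if $\partial\in\operatorname{End}_{\mathfrak{sq}}(M)$ is odd and $[\overline H,\partial]=\pm2$, then
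$$\operatorname{Hom}_{\mathfrak{sq}}(M,M')=\operatorname{Hom}_{\mathfrak g}(M,M')\oplus\operatorname{Hom}_{\mathfrak g}(M,M')\,\partial. \tag{6.1}$$
Such a $\partial$ exists for projective $M$, because the surjection $\operatorname{Coind}\operatorname{Res}M\to\Pi M$ splits. In particular, different cores remain orthogonal after restriction.

On $P^0$ and on each $L_K(\nu)$, the $\mathfrak g$-endomorphisms form a Clifford algebra of rank $\bar n$. So there is a unique odd $\mathfrak{sq}(n)$-endomorphism $\zeta$ that supercommutes with them and satisfies $[\overline H,\zeta]=2$. Over $K$ it extends to all modules, and supercommutes with all $\mathfrak g$-homomorphisms.

Let $\overline H_i$ be the odd diagonal matrix units. By the same uniqueness, $\zeta$ acts on the highest weight space of $L_K(\nu)$ as $\sum_i\overline H_i/\tilde\nu_i$. Hence
$$\zeta^2=\sum_i1/\tilde\nu_i\quad\text{on }L_K(\nu). \tag{6.2}$$

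**Lemma 6.1.** *On $M\otimes V$ over $K$, we have $\zeta_M\otimes1-\zeta_{M\otimes V}=\alpha\,cx^{-1}$, where $\alpha=\pm\sqrt{-1}$ does not depend on $M$.*

*Proof.* Take $M=L_K(\nu)$. The difference is an odd $\mathfrak g$-endomorphism that supercommutes with $\operatorname{End}M$ and with $c$. On the $j$-th component it therefore equals $\alpha_jcx^{-1}$ for a scalar $\alpha_j$. Squaring $\zeta_M\otimes1$ and using (6.2) gives $\alpha_j^2=-1$.

Its commutator with $x$ is $2\alpha_jc$. On the other hand, this commutator equals $[\zeta_M\otimes1,x]$. Since $[u,\zeta_M]=2\operatorname{otr}(u)$ for $u\in\mathfrak g$, the latter is a fixed operator on $V$, independent of $M$ and $j$. ∎

### 6.2 Proof of Theorem 2.5

By Lemma 6.1, $\zeta+\alpha\sum_kc_kx_k^{-1}$ equals $\zeta_{P^0}\otimes1$, so it preserves the lattice $P^0\otimes V^{\otimes d}$.

On $M_w$, the terms with $w_k\ne0$ are integral. For the $a$-th zero, (4.3) gives
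$$c_kx_k^{-1}\equiv\sqrt{-1}\,\hbar^{-2}(-1)^a\gamma_a\pmod{\hbar^2R\gamma_a}.$$
For any tangle put $\Omega=\sum_{a=1}^z(-1)^a\gamma_a$. It follows that, for a fixed choice of sign,
$$\partial=\pm\zeta+\hbar^{-2}\Omega$$
preserves every $P_w$. It supercommutes with $\mathcal B$.

On $W(D)$, the supercommutator with $\Omega$ is the operator $\sum_p\Gamma_p^{-1}$. Each arc $\{p,p'\}$ contributes $\pm(\Gamma_p-\Gamma_{p'})$ to this sum, so the operator kills $g_D$. Its anticommutator with each $\Gamma_p$ is $2$. It therefore lowers degrees by $2$ and induces the derivation $\Theta$.

Thus $[\partial,\cdot\,]=\hbar^{-2}[\Omega,\cdot\,]$ preserves $\mathcal H$ and reduces to $\Theta$ modulo $\hbar$. Writing a cup diagram as a summand of a word, we see that the same formula defines an integral endomorphism $\partial$ of each $P_\lambda$.

It remains to compute $\partial^2$. We have $\Omega^2=-\bar\ell$, and a strictly decreasing weight with core $\chi$ has $\bar\ell$ zero entries. So $t^{-1}\Omega^2$ cancels the pole in (6.2), and
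$$\partial^2=\sum_{b\in\chi}\frac1{b+t}+\sum_{\substack{a\le N\\ a\text{ free}}}\frac{t(1+\epsilon_a)}{t^2-a^2},$$
where $\epsilon_a$ is the colour of the particle at site $a$.

On a hook or ray, $\epsilon_a$ is constant, so its term vanishes modulo $\hbar\mathcal H$. On a cup $C=(a,b)$, formula (3.1) gives $\epsilon_a=-\epsilon_b=(-1)^{\ell+p(a)+1}s_C$. Reducing modulo $\hbar$ yields the defining relation of $A_\chi^{\mathfrak{sq}}$.

By (6.1), the homomorphisms between the restricted projectives are given by $A_\chi^{\mathfrak{sq}}\otimes\mathrm{Cl}_{\overline{|\chi|}}$ over every finite set of weights. The limit argument of Section 4.4 finishes the proof. ∎
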